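\documentclass{amsart}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rhp}[thm]{Riemann--Hilbert Problem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Time Periodic Solutions of the KdV Equation]{The Classification of Time Periodic Solutions of the Korteweg--de Vries Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all smooth real solutions of the KdV equation on the line that are periodic in time, with no assumption at spatial infinity. Every such solution is bounded. It is either almost periodic in space, or it consists of a single standing soliton on an almost periodic background. The solutions are in one-to-one correspondence with free data: a comb domain of opening $3\pi/2$, a divisor, and the position of the soliton if there is one. This is the temporal counterpart of the theorems of Marchenko--Ostrovskii and McKean--Trubowitz. We also prove that every time periodic solution on a half line converges at infinity to one of the almost periodic solutions, and that there are infinite gap solutions which are periodic in both space and time.
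\end{abstract}

\maketitle

\section{Introduction}

Fix $T>0$. A \emph{$T$-periodic solution} on an interval $I$ is a real function $u\in C^\infty(I\times\R)$ that satisfies $u(x,t+T)=u(x,t)$ and the Korteweg--de Vries (KdV) equation
\begin{equation}\label{eq:kdv}
u_t-6uu_x+u_{xxx}=0 .
\end{equation}
The interval will be the line or a half line, and nothing is assumed about $u$ as $|x|\to\infty$.

Equation \eqref{eq:kdv} is the compatibility condition of the Lax pair
\begin{equation}\label{eq:lax}
L\psi:=-\psi''+u\psi=\lambda\psi,\qquad \psi_t=(2u+4\lambda)\psi'-u'\psi,
\end{equation}
where a prime denotes $\partial_x$. We call a solution of both equations a \emph{Lax solution}. If $u$ is $T$-periodic, the shift $t\mapsto t+T$ acts on the two-dimensional space of Lax solutions. Half of its trace is an entire function $\Delta(\lambda)$, the \emph{temporal discriminant}. It can be computed from the time series of $u,u_x,u_{xx}$ at any one point $x$. We write $k=\sqrt\lambda$, with $\im k>0$ for $\lambda\notin[0,\infty)$.

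Periodicity in space has been understood since the 1970s. Marchenko and Ostrovskii \cite{MO} parametrized the spectra of Hill's operators by conformal maps onto combs. McKean and Trubowitz \cite{MT} showed that the smooth potentials with a given spectrum form a torus, and that spatially periodic solutions are almost periodic in time. The last statement extends to classes of reflectionless almost periodic data \cite{BDGL,EVY}, although almost periodicity can be lost for general data \cite{CKV}.

Much less is known about periodicity in time. The standard examples are the finite gap solutions \cite{IM} with commensurate frequencies, and the breathers formed by a soliton on a cnoidal wave \cite{KM,HMP}. Mu\~noz and Ponce \cite{MP} excluded standing breathers among sufficiently decaying solutions. On a half line, time periodic solutions describe the response to a periodic wavemaker \cite{BSZ}, and the Floquet theory of the second Lax equation has been used to study the analogous problem for the nonlinear Schr\"odinger equation \cite{LF}. The closest work to ours is that of McLaughlin and Nabelek \cite[Section 7]{MN}. They consider solutions obtained from their infinite gap matrix Riemann--Hilbert problem on a spectrum $E$, and show that such a solution is $T$-periodic if the following scalar problem can be solved.

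\begin{rhp}\label{rhp}
Find a function $r$ such that:
\begin{enumerate}
\item $r$ is holomorphic in $\C\setminus E$, with continuous boundary values $r_\pm$ on $E$.
\item $r_+r_-=1$ on $E$.
\item $r=e^{4iTk^3}(1+O(k^{-1}))$ as $\lambda\to\infty$ outside a narrow sector around the positive axis.
\item $|r|\le Ce^{C|\lambda|^2}$ away from the gaps.
\end{enumerate}
\end{rhp}

This leaves open whether the condition is necessary, which sets $E$ satisfy it, and whether any infinite gap set does. It also leaves open whether there are time periodic solutions of a different nature, for instance unbounded or spatially disordered ones. In this paper we answer these questions. The answer is expressed through the following sets.

\begin{defn}\label{def:comb}
Let $Q=\{\re z\ge0,\ \im z\le0\}$ be the closed fourth quadrant. A \emph{comb} is a set
\begin{equation}
K=Q\cup[-\ell,0]\cup\bigcup_{n\pi\ge-\ell}[n\pi,n\pi+ih_n^+]\cup\bigcup_{-\ell\le n\pi<0}[n\pi-ih_n^-,n\pi],
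\end{equation}
where $n$ runs over integers, $\ell\ge0$, $h_n^\pm\ge0$, and $h_n^+=O(n^{-N})$ for every $N$. The point $-\ell$ is the \emph{tip}. The comb is \emph{barred} if it contains a vertical segment with the tip as an interior point. It is \emph{critical} if $\ell\in\pi\Z$ and it is not barred.
\end{defn}

We show in Section \ref{sec:comb} that for each comb there is a unique conformal map $\Theta_K$ of the upper half plane $\C^+$ onto $\C\setminus K$ such that
\begin{equation}\label{eq:norm}
\Theta_K(\lambda)=4Tk^3+O(k^{-1})
\end{equation}
in closed subsectors of $\C^+$. Let $E(K)$ be the closure of $\{\lambda\in\R:\Theta_K(\lambda)\in\R\setminus\pi\Z\}$. It is a half line with gaps, and the gaps are mapped onto teeth of $K$. If $K$ is barred, there is exactly one point $\lambda_*\in\R\setminus E(K)$ at which $\Theta_K$ is real. It corresponds to the tip approached from the left.

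For example, the constant solution $u=c$ has $\Theta_K=T(4\lambda+2c)\sqrt{\lambda-c}$. If $c<0$, then $\ell>0$ and there are no teeth. If $c>0$, then $\ell=0$ and there is a single tooth at the origin. This comb is barred, and $\lambda_*=-c/2$ is the eigenvalue of the soliton that stands still on the level $c$.

A \emph{divisor} $\cD$ on $E(K)$ assigns to each closed gap a point $\mu_j$ and a signature $\sigma_j$, with $\sigma_j=\pm1$ at interior points and $\sigma_j=0$ at the ends. The divisors form a torus. They label the reflectionless potentials with spectrum $E(K)$, as we recall in Section \ref{sec:inverse}. Our main result is the following.

\begin{thm}\label{thm:main}
\leavevmode
\begin{enumerate}
\item For every comb $K$ and every divisor $\cD$ on $E(K)$, the corresponding reflectionless potential is the initial value of exactly one $T$-periodic solution $u_{K,\cD}$ on $\R$. This solution is Bohr almost periodic on $\R^2$, and $\Delta=\cos\Theta_K$.
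\item Let $K$ be barred, and let $\psi$ be a real Lax solution for $u_{K,\cD}$ at $\lambda_*$ with $\int_0^\infty\psi(y,0)^2dy=1$. For every $\gamma>0$,
\begin{equation}\label{eq:breather}
u_{K,\cD,\gamma}=u_{K,\cD}-2\partial_x^2\log\Big(1+\gamma\int_x^\infty\psi(y,t)^2\,dy\Big)
\end{equation}
is a $T$-periodic solution on $\R$ with spectrum $E(K)\cup\{\lambda_*\}$. It converges exponentially to solutions of type (1) as $x\to\pm\infty$.
\item Every $T$-periodic solution on $\R$ occurs exactly once in (1) and (2). It is bounded together with all its derivatives.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
\leavevmode
\begin{enumerate}
\item Riemann--Hilbert problem \ref{rhp} is solvable on the essential spectrum of every $T$-periodic solution on $\R$. A smooth spatially periodic solution is $T$-periodic if and only if its spectrum is $E(K)$ for a comb $K$.
\item Let $u$ be a smooth real solution on $\R^2$ with $u(x+a,t+T)=u(x,t)$ for some $a$. If $u(x,0)\to0$ as $x\to+\infty$, or as $x\to-\infty$, then $u$ is zero or a single soliton.
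\end{enumerate}
\end{cor}

On a half line there are many more solutions, but they all have the same far fields. By the symmetry $(x,t)\mapsto(-x,-t)$ it is enough to consider right half lines.

\begin{thm}\label{thm:half}
Let $u$ be a $T$-periodic solution on a right half line. Then $\Delta=\cos\Theta_K$ for a unique comb $K$, and there is a unique divisor $\cD$ such that
\begin{equation}
\sup_t|u(x,t)-u_{K,\cD}(x,t)|\to0\qquad\text{as }x\to+\infty .
\end{equation}
The convergence is exponential unless $K$ is critical.
\end{thm}

The stationary solution $2/x^2$ shows that the exception is needed. Finally, we show that the two periodicity conditions of \cite{MN} can hold simultaneously on an infinite gap spectrum. This is in contrast with the elliptic sinh-Gordon equation, whose doubly periodic solutions are all of finite type \cite{PS}.

\begin{thm}\label{thm:double}
For every $T>0$ there is a dense $G_\delta$ set of $c\in\R$ for which \eqref{eq:kdv} has a smooth real solution with mean $c$, period $1$ in $x$, period $T$ in $t$, and infinitely many open gaps.
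\end{thm}

In Section \ref{sec:floquet} we show that time periodicity alone forces a uniform local bound, so that the Weyl solutions of $L$ are Floquet solutions in time. Section \ref{sec:asym} contains asymptotic expansions, and Section \ref{sec:PL} a uniqueness lemma. In Section \ref{sec:comb} we prove that the logarithm of the Floquet multiplier is a comb map, and that the map exists for every comb. Section \ref{sec:inverse} constructs and characterizes the solutions $u_{K,\cD}$. The three theorems are proved in Sections \ref{sec:line}, \ref{sec:half} and \ref{sec:double}.

\section{Floquet Theory in Time}\label{sec:floquet}

We write $W(\varphi,\psi)=\varphi\psi'-\varphi'\psi$. If $\varphi,\psi$ are Lax solutions with parameters $\mu,\lambda$, then \eqref{eq:lax} gives
\begin{equation}\label{eq:J}
W(\varphi,\psi)'=(\mu-\lambda)\varphi\psi,\qquad (\varphi\psi)_t=J(\varphi,\psi)',
\end{equation}
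where $J(\varphi,\psi)=4\varphi'\psi'+(4\lambda+4\mu-2u)\varphi\psi$. For $\mu=\lambda$ the Wronskian is independent of $x$ and $t$.

The first lemma removes all assumptions at infinity. It combines the test function method \cite{MiPo} with Kato's smoothing identity \cite{Kato}.

\begin{lma}\label{lma:apriori}
Let $u$ be a $T$-periodic solution on $I$. There is a constant $C$ such that
\begin{equation}\label{eq:tame}
\sup_t\int_{y-1}^{y+1}u(x,t)^2\,dx\le C\qquad\text{whenever }[y-3,y+3]\subset I .
\end{equation}
\end{lma}

\begin{proof}
Let $\av{\cdot}$ denote the average over a period in $t$. The conservation laws $u_t=(3u^2-u'')'$ and $(u^2)_t=(4u^3+3u'^2-(u^2)'')'$ give constants $P_1,P_2$ with
\begin{equation}\label{eq:flux}
3\av{u^2}=\av{u}''+P_1,\qquad 3\av{u'^2}=\av{u^2}''-4\av{u^3}+P_2 .
\end{equation}
The constants below depend only on $T,P_1,P_2$. Let $\chi=\zeta^4$, where $\zeta$ is a cutoff supported in $[y-3,y+3]$ and equal to $1$ on $[y-2,y+2]$. The first identity gives
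\[
3\int\chi\av{u^2}=P_1\int\chi+\int\chi''\av u\le P_1\int\chi+\int\chi\av{u^2}+\int\frac{\chi''^2}{4\chi}.
\]
Hence $\int_{y-2}^{y+2}\av{u^2}\le C$.

For $1\le r\le2$ define, with integrals over $[y-r,y+r]$,
\[
A(r)=\sup_t\int u^2,\qquad B(r)=\int\av{u'^2},\qquad G(r)=\int\av{|u|^3},\qquad X=1+A+B .
\]
The inequality $\|u\|_\infty\le C(\|u\|_2^{1/2}\|u'\|_2^{1/2}+\|u\|_2)$, H\"older's inequality in $t$ and the bound just proved give $G\le CA^{1/2}(1+B^{1/4})\le CX^{3/4}$.

Let $r+2\delta\le2$. Testing the second identity in \eqref{eq:flux} with a cutoff gives $B(r+\delta)\le C\delta^{-2}+CG(r+2\delta)$. A periodic function is bounded by its mean plus its variation over a period. Applied to a localized integral of $u^2$, this and the second conservation law give
\[
A(r)\le C\delta^{-3}+C\delta^{-1}\big(B(r+\delta)+G(r+\delta)\big).
\]
Thus $X(r)\le C\delta^{-3}X(r+2\delta)^{3/4}$. We iterate along $r_n=2-2^{-n}$. Since $X(2)<\infty$, we obtain $X(1)\le\prod_{n\ge0}(C8^n)^{(3/4)^n}<\infty$.
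\end{proof}

We call a smooth real solution \emph{tame} if it satisfies \eqref{eq:tame}. In the half line case we translate so that $I\supset[-3,\infty)$, and work on $x\ge0$.

\begin{lma}\label{lma:weyl}
Let $u$ be tame, and let $\psi$ be a Lax solution. If $\psi$ is square integrable at $+\infty$, or decays exponentially there, at one time, then the same holds for $\psi$ and $\psi'$, locally uniformly in $t$. For each $\lambda$ such a solution is unique up to a factor. For two such solutions, $\partial_t\int_x^\infty\varphi\psi=-J(\varphi,\psi)$.
\end{lma}

\begin{proof}
By \eqref{eq:tame} and the first equation in \eqref{eq:lax}, $|\psi(x)|^2+|\psi'(x)|^2$ is comparable to $\int_y^{y+1}|\psi|^2$ for $|x-y|\le3$, with constants depending only on $\lambda$ and $C$. Let $n(y,t)=\int\chi(x-y)|\psi|^2dx$ for a fixed bump function $\chi$. Formula \eqref{eq:J} with $\varphi=\bar\psi$ gives $|n_t|\le Cn$, uniformly in $y$. This proves the first claim. Two square integrable solutions with the same parameter have a Wronskian that tends to zero, so they are dependent. The last claim follows by integrating \eqref{eq:J} against a cutoff that moves to infinity.
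\end{proof}

For $\lambda\notin\R$, Weyl's theory provides such a solution $\psi_+$. The Weyl function $m_+=\psi_+'/\psi_+$ is a Herglotz function of $\lambda$, that is, it maps $\C^+$ holomorphically into $\C^+$. We use two further standard facts. First, $\psi_+$ can be chosen locally holomorphic, and decays exponentially, off the essential spectrum of the half line operator. Second, $m_+(x_1,t,\cdot)$ determines $u(x,t)$ for $x\ge x_1$ (the Borg--Marchenko theorem). On the line there is also a Weyl solution $\psi_-$ at $-\infty$, and we put $m_-=\psi_-'/\psi_-$.

Now let $u$ be $T$-periodic. By Lemma \ref{lma:weyl}, $\psi_+(x,t+T)=e^{i\Theta}\psi_+(x,t)$, where
\begin{equation}\label{eq:Theta}
i\Theta(\lambda)=\int_0^T\big((2u+4\lambda)m_+-u'\big)\,dt .
\end{equation}
The function $\Theta$ is holomorphic in $\C^+$ and independent of $x$, and
\begin{equation}
\Delta=\cos\Theta .
\end{equation}
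Where $\sin\Theta\ne0$ there is a second Floquet solution, with multiplier $e^{-i\Theta}$. On the line it is $\psi_-$. On a half line we take this as the definition of $\psi_-$ and $m_-$.

Let $M(x,t,\lambda)$ be the matrix that carries $(\psi,\psi')^{\mathsf T}$ from $(x,t)$ to $(x,t+T)$, and let $b=M_{12}$. These are real entire functions of $\lambda$. Diagonalizing $M$ gives
\begin{equation}\label{eq:g}
g:=\frac{\psi_+\psi_-}{W(\psi_+,\psi_-)}=\frac1{m_--m_+}=\frac{ib}{2\sin\Theta},\qquad
m_\pm=\frac{b'/2\pm i\sin\Theta}{b}.
\end{equation}
On the line $g$ is the diagonal Green's function, which is Herglotz. On a half line it may have poles in $\C^+$.

\section{Asymptotic Expansions}\label{sec:asym}

The Riccati equation $w'+w^2=u-\lambda$ has the formal solution
\begin{equation}\label{eq:formal}
w=ik+\frac{u}{2ik}-\frac{u'}{(2ik)^2}+\frac{u''-u^2}{(2ik)^3}+\cdots .
\end{equation}
It also satisfies $w_t=((2u+4\lambda)w-u')'$ term by term. These are the conservation laws of \cite{MGK}. Let $w_n$ be the sum of the terms through order $k^{-n}$, so that $w_n'+w_n^2-u+\lambda=O(k^{-n})$.

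\begin{lma}\label{lma:m}
Let $u$ be tame, and let $\lambda\to\infty$ with $\im k\ge\epsilon|k|$. Then $m_+=ik+O(1)$ uniformly in $x\ge0$ and $t$, and $m_+=w_n+O(k^{-n-1})$ locally uniformly. If $u$ is $T$-periodic, then $\Theta=4Tk^3+O(k^{-1})$, and $i\Theta$ is real for large negative $\lambda$.
\end{lma}

\begin{proof}
By \eqref{eq:tame}, the map $f\mapsto-\int_x^\infty e^{2ik(y-x)}(u-f^2)\,dy$ is a contraction of the unit ball of $L^\infty(0,\infty)$ when $\im k$ is large. For its fixed point, $\exp\int(ik+f)\,dx$ is a decaying solution of $L\psi=\lambda\psi$. Hence $m_+=ik+f$. The difference $d=m_+-w_n$ satisfies $d'+(m_++w_n)d=O(k^{-n})$, and $\re(m_++w_n)\le-\im k$. Integrating from $x+1$ to $x$ gives $d=O(k^{-n-1})$. The claims about $\Theta$ follow from \eqref{eq:Theta} and \eqref{eq:formal}.
\end{proof}

A ray from the origin in $\C^+$ is \emph{good} if its argument is not $2\pi/3$. On a good ray $|\im k^3|$ is comparable to $|k|^3$. For fixed $x$, let $Y(t,\lambda)$ be the transfer matrix from $(x,0)$ to $(x,t)$, and put
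\[
S(t,\lambda)=\begin{pmatrix}1&1\\ m_+(x,t,\lambda)&m_-(x,t,\lambda)\end{pmatrix}.
\]

\begin{lma}\label{lma:Y}
Let $u$ be tame on the line, or $T$-periodic on a half line. For $|k|\ge1$ and bounded $t$,
\begin{equation}\label{eq:Ybound}
\|Y(t,\lambda)\|\le\exp\big(4|t\im k^3|+C|k|\big).
\end{equation}
The same bound with $t=T$ holds for $M$. On good rays $m_\pm=\pm ik+O(k^{-1})$, and
\begin{equation}\label{eq:YS}
Y(t)S(0)=S(t)\operatorname{diag}(e_+,e_-),\qquad e_\pm=e^{\pm4ik^3t}(1+O(k^{-1})).
\end{equation}
\end{lma}

\begin{proof}
In the variables $z_\pm=\psi\pm\psi'/(ik)$ the time evolution is $z_t=\operatorname{diag}(4ik^3,-4ik^3)z+O(k)z$. This gives \eqref{eq:Ybound}.

On the line, the expansion of $m_-$ follows from Lemma \ref{lma:m} by symmetry. In the periodic case, $\zeta=z_+/z_-$ satisfies $\zeta_t=8ik^3\zeta+O(k)(1+|\zeta|^2)$. On a good ray, a disc $|\zeta|\le C|k|^{-2}$ is therefore invariant in one of the two time directions. It contains a fixed point of the period map. This fixed point is a Floquet solution with slope $-ik+O(k^{-1})$, and so it is $\psi_-$.

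Finally, $e_+=\exp\int_0^t((2u+4\lambda)m_+-u')\,dt$ is estimated by Lemma \ref{lma:m}, and $e_+e_-=\det S(0)/\det S(t)=1+O(k^{-2})$.
\end{proof}

\begin{lma}\label{lma:real}
Let $u$ be $T$-periodic. For every $N$ there is a real Laurent polynomial $\theta_N(k)=4Tk^3+O(k^{-1})$ such that $\Delta(k^2)=\cos\theta_N(k)+O(k^{-N})$ as $k\to+\infty$.
\end{lma}

\begin{proof}
Take $n=N+3$ and $p=(2u+4\lambda)w_n-u'$. Write $(\psi,\psi')=z_1(1,w_n)+z_2(1,\bar w_n)$. This change of variables is periodic in $t$. By the two equations satisfied by \eqref{eq:formal},
\[
z_t=\big(\operatorname{diag}(p,\bar p)+O(k^{-N})\big)z .
\]
Here $\re p=O(1)$, and $\det M=1$ gives $\re\int_0^Tp\,dt=O(k^{-N})$. The lemma follows with $\theta_N=\im\int_0^Tp\,dt$.
\end{proof}

\section{Consequences of the Phragm\'en--Lindel\"of Theorem}\label{sec:PL}

The Phragm\'en--Lindel\"of theorem, applied in finitely many narrow sectors, and Liouville's theorem give the following statement.

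\begin{prop}\label{prop:PL}
A real entire function of finite order which is $O(|\lambda|^p)$ on every good ray is a polynomial of degree at most $p$.
\end{prop}

We will check finite order by three standard remarks. A Herglotz function and its reciprocal are $O((1+|\lambda|^2)/\im\lambda)$. An entire function bounded by $e^{C(1+|\lambda|)^p}|\im\lambda|^{-q}$ has finite order, by the mean value inequality for the logarithm of its modulus. An entire quotient of entire functions of finite order has finite order.

The next lemma is the uniqueness argument of \cite[Section 5]{MN}, written in terms of Weyl functions.

\begin{lma}\label{lma:unique}
Let $S_1,S_2$ be matrices of the form $S$, built from meromorphic functions on $\C^+$ with $m_\pm=\pm ik+O(k^{-1})$ on good rays. Let $R$ be a real entire matrix of finite order with $RS_1=S_2\operatorname{diag}(d_+,d_-)$, where $d_\pm=1+O(k^{-1})$ on good rays. Then $R$ is the identity and $S_1=S_2$.
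\end{lma}

\begin{proof}
On good rays the diagonal entries of $R$ tend to $1$, $R_{12}$ tends to $0$, and $R_{21}$ is bounded. By Proposition \ref{prop:PL}, $R=\left(\begin{smallmatrix}1&0\\ \alpha&1\end{smallmatrix}\right)$ for a constant $\alpha$. The two pairs $m_\pm$ then differ by $\alpha$, and their expansions force $\alpha=0$.
\end{proof}

\begin{cor}\label{cor:unique}
Let $u_1,u_2$ be solutions as in Lemma \ref{lma:Y} whose functions $m_\pm$ agree at $(x_1,0)$. Then $u_1=u_2$ for $x\ge x_1$ and all $t$. If both are solutions on the line, then $u_1=u_2$ everywhere.
\end{cor}

\begin{proof}
Apply Lemma \ref{lma:unique} to $R=Y_2(t)Y_1(t)^{-1}$, and then the Borg--Marchenko theorem.
\end{proof}

\section{The Spectra of Time Periodic Solutions}\label{sec:comb}

Let $u$ be $T$-periodic on the line or on a half line, and let $E$ be the closure of $\{\lambda\in\R:|\Delta|<1\}$. This set is bounded below by Lemma \ref{lma:m} and unbounded above by Lemma \ref{lma:real}. Since $\Delta$ is entire,
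\[
E=[E_0,\infty)\setminus\bigcup_{j\ge1}(E_{2j-1},E_{2j}),\qquad E_0<E_1<E_2<\cdots,
\]
where the edges $E_j$ are the real zeros of odd order of $1-\Delta^2$. By \eqref{eq:Ybound} there are $O(r^{3/2})$ gaps below $r$. By Lemma \ref{lma:real}, in the gaps both $|\Delta|-1$ and $\sin^2\theta_N$ are $O(k^{-N})$. As $d\theta_N/dk\sim12Tk^2$, it follows that
\begin{equation}\label{eq:gaps}
\sum_j(E_{2j}-E_{2j-1})(1+|E_{2j}|)^N<\infty\qquad\text{for every }N .
\end{equation}

For any points $\mu_j\in[E_{2j-1},E_{2j}]$, the product
\begin{equation}\label{eq:prod}
g_\mu(\lambda)=\frac{i}{2\sqrt{\lambda-E_0}}\prod_j\frac{\lambda-\mu_j}{\sqrt{\lambda-E_{2j-1}}\sqrt{\lambda-E_{2j}}}
\end{equation}
is a Herglotz function, and $g_\mu\sim i/(2k)$ on rays in $\C^+$. It is positive on $(-\infty,E_0)$, has the sign of $\lambda-\mu_j$ in the $j$th gap, and satisfies $-ig_\mu>0$ inside the bands.

\begin{prop}\label{prop:direct}
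The function $\Theta$ maps $\C^+$ conformally onto $\C\setminus K$ for a comb $K$. There are points $\xi_j$ in the open gaps and a point $\xi_0\in\R$ such that
\begin{equation}\label{eq:SC}
\frac{d\Theta}{d\lambda}=-12iT(\lambda-\xi_0)\,g_\xi(\lambda).
\end{equation}
\end{prop}

\begin{proof}
Since $e^{i\Theta}=\Delta\pm\sqrt{\Delta^2-1}$, the function $\Theta$ extends continuously to $\R$, and analytically across $\R$ except at the edges. It is real on $E$. On each component of $\R\setminus E$ its real part is a constant in $\pi\Z$, and on $(-\infty,E_0)$ this constant is $0$. As $\im\Theta$ vanishes at both ends of a gap, each gap contains a critical point $\xi_j$.

Let $H=i\Theta_\lambda/g_\xi$. The only poles of $\Theta_\lambda^2=\Delta_\lambda^2/(1-\Delta^2)$ are simple poles at edges. Hence $H$ is locally bounded up to $\R$. It is real on $\R$, and so it is entire. The identity $(\Delta^2-1)H^2=\Delta_\lambda^2/g_\xi^2$ shows that it has finite order. Lemma \ref{lma:m} and Cauchy's estimate give $\Theta_\lambda\sim6Tk$ on rays in $\C^+$, so $H\sim12T\lambda$ there. Proposition \ref{prop:PL} gives \eqref{eq:SC}. For finite gap spectra this count of critical points is familiar; see for example \cite{MLT}.

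We now follow $\Theta(\lambda)$ as $\lambda$ increases along $\R$. It first comes up the negative imaginary axis. On the bands it moves along the real axis, to the left for $\lambda<\xi_0$ and to the right for $\lambda>\xi_0$. A gap to the left of $\xi_0$ produces a downward tooth at a multiple of $\pi$, and a gap to the right produces an upward tooth. There are three possibilities for the turning point.
\begin{enumerate}
\item If $\xi_0\in E$, the curve turns at the tip $-\ell=\Theta(\xi_0)$, and no vertical segment crosses the tip.
\item If $\xi_0$ lies in the $j$th gap, then $\xi_0\ne\xi_j$, since $\im\Theta$ is not monotone there. In this gap $\im\Theta$ decreases, increases, and decreases again. It therefore has exactly one interior zero $\lambda_*$, and the curve traces a bar across the tip.
\item If $\xi_0<E_0$, then $\im\Theta$ passes through $0$ at one point $\lambda_*<\xi_0$ and returns to $0$ at $E_0$. In this case $\ell=0$ and $h_0^+>0$.
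\end{enumerate}

Every interval $[r_0,2r_0]$ with $r_0$ large contains a point $r$ at distance at least $r^{-2}$ from the gaps. By \eqref{eq:gaps}, $g_\xi\sim i/(2k)$ uniformly on the semicircles $|\lambda|=r$. Integrating \eqref{eq:SC} along them gives $\Theta\sim4Tk^3$ uniformly. In particular $\re\Theta\to+\infty$, and $\re\Theta=O(\lambda^{3/2})$, as $\lambda\to+\infty$. The height $h$ of the tooth of a gap satisfies $\cosh h=\max|\Delta|=1+O(k^{-N})$, with the maximum taken over the gap. Hence $h_n^+$ decays faster than every power of $n$, and $\Theta(\R)=\partial K$ for a comb $K$.

The curve $\Theta(\R)$ consists of $\partial Q$ and of slits traversed once in each direction. The argument principle in the half discs $|\lambda|<r$ shows that $\Theta$ takes each value in $\C\setminus K$ exactly once, and no value in the interior of $Q$. Suppose that $\Theta(\lambda_0)=\Theta(s)$ with $\lambda_0\in\C^+$ and $s\in\R$. By the open mapping theorem, a nonempty open set of values would be taken both near $\lambda_0$ and near $s$. This is impossible, so $\Theta$ takes no value on $\partial K$.
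\end{proof}

\begin{rmk}\label{rmk:zeros}
Formula \eqref{eq:SC} gives the orders of the real zeros of $\sin\Theta$. If $K$ is barred, there is a simple zero at $\lambda_*$, and otherwise there is no zero in $\R\setminus E$. Zeros inside the bands have order $1$, and zeros at the edges have order $\frac12$, with one exception. If $K$ is critical, then $\xi_0\in E$ is a zero of order $\nu=2$ inside a band, or $\nu=\frac32$ at an edge. For critical combs we write $\lambda_*=\xi_0$.
\end{rmk}

We now go in the opposite direction, with no solution given.

\begin{prop}\label{prop:inverse}
For every comb $K$ there is a unique conformal map $\Theta_K:\C^+\to\C\setminus K$ satisfying \eqref{eq:norm}. The function $\cos\Theta_K$ is entire and of finite order. For $n\ge1$ and $h_n^+>0$, the gap $G_n$ of the tooth at $n\pi$ satisfies
\begin{equation}\label{eq:location}
|G_n|\le Ch_n^+,\qquad \lambda=\Big(\frac{n\pi}{4T}\Big)^{2/3}+O(n^{-2/3})\quad\text{for }\lambda\in G_n .
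\end{equation}
\end{prop}

\begin{proof}
Let $\Theta$ be a conformal map onto $\C\setminus K$ that fixes $\infty$. It is unique up to an increasing affine change of $\lambda$. By Carath\'eodory's theorem it extends continuously to $\R$ and runs along $\partial K$ in order. Taking $\arg\Theta\in(0,3\pi/2)$, we obtain a Herglotz function $Z=(\Theta/4T)^{2/3}$. Its imaginary part is bounded on $\R$ and unbounded in $\C^+$. By the Herglotz representation $Z(iy)\sim iAy$ with $A>0$, and we rescale $\lambda$ so that $A=1$.

Suppose that $Z$ maps an interval $G$ into a closed half disc of radius $d$ centered on $\R$. Then $|G|\le4d$. Indeed, by the maximum principle, the harmonic measure of $G$ at $iy$ is at most the harmonic measure of the half disc at $Z(iy)$. As $y\to\infty$, these are asymptotic to $|G|/(\pi y)$ and $4d/(\pi y)$.

We apply this to $G_n$, and to the interval from $E_0=\min E(K)$ to $\sup G_n$. We get $|G_n|\le Ch_n^+$ and $\sup G_n\le Cn^{2/3}$. On $\R$ the function $\im Z$ vanishes outside the $G_n$ and a bounded set, so it is integrable. After a unique translation of $\lambda$,
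\begin{equation}\label{eq:Z}
Z(\lambda)=\lambda+\frac1\pi\int\frac{\im Z(s)}{s-\lambda}\,ds .
\end{equation}
Thus $Z=\lambda+O(\lambda^{-1})$ in closed subsectors of $\C^+$, which is \eqref{eq:norm}. No other affine normalization satisfies \eqref{eq:norm}.

Call $r$ admissible if $\operatorname{dist}(r,G_n)\ge n^{-2}$ for all $n$. A gap that meets $[r/2,\infty)$ has $n\ge cr^{3/2}$. Hence the inadmissible points beyond $r$ have measure $O(r^{-3/2})$. For the same reason \eqref{eq:Z} gives $Z=\lambda+O(\lambda^{-1})$ uniformly on semicircles of admissible radius. Since $\re\Theta$ is monotone for large real $\lambda$, it follows that $\re\Theta=4T\lambda^{3/2}+O(\lambda^{-1/2})$ for all large real $\lambda$. This proves \eqref{eq:location}.

The function $\cos\Theta$ is real on $\R$, so it is entire by reflection. It is $O(e^{Cr^{3/2}})$ on circles of admissible radius $r$, and therefore it has finite order.
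\end{proof}

By uniqueness, the function $\Theta$ of a $T$-periodic solution is $\Theta_K$, and $E=E(K)$. We call $K$ the comb of the solution. It is determined by $\Delta$, because \eqref{eq:norm} fixes the branch of $\arccos\Delta$.

\section{Inverse Spectral Theory}\label{sec:inverse}

Fix a comb $K$, and write $E=E(K)$ and $\Theta=\Theta_K$. By \eqref{eq:location} the set $E$ satisfies \eqref{eq:gaps}, and the bands adjacent to $G_n$ have length at least $cn^{-1/3}$. In particular $E$ is \emph{homogeneous}: there is $\epsilon>0$ with $|E\cap(\lambda-r,\lambda+r)|\ge\epsilon r$ for all $\lambda\in E$ and $r>0$. A potential is \emph{reflectionless} if $m_-=\overline{m_+}$ almost everywhere on its spectrum. We use the following known result.

\begin{thm}[Sodin--Yuditskii \cite{SY}; see also Craig \cite{Cr}]\label{thm:SY}
Let $E$ be a homogeneous closed set obtained from a half line by removing gaps of finite total length. The reflectionless potentials with spectrum $E$ are Bohr almost periodic, and they are in bijection with the divisors on $E$.
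\end{thm}

For our sets, the potential with divisor $\cD$ is the one whose Weyl functions at $x=0$ are
\begin{equation}\label{eq:mD}
m_\pm^\cD=\eta\mp\frac1{2g_\mu},\qquad \eta=\sum_j\frac{\sigma_j\kappa_j}{\mu_j-\lambda},\qquad \kappa_j=\frac1{2\,\partial_\lambda g_\mu(\mu_j)},
\end{equation}
where $\kappa_j=0$ if $\mu_j$ is an edge. The separation of the gaps gives
\begin{equation}\label{eq:kappa}
0\le\kappa_j\le C(E_{2j}-E_{2j-1})(1+|E_{2j}|)^{1/2}.
\end{equation}
The same constant works if some of the gaps are filled in.

\begin{prop}\label{prop:exist}
Part (1) of Theorem \ref{thm:main} holds, and all derivatives of $u_{K,\cD}$ are bounded.
\end{prop}

\begin{proof}
We first construct a bounded solution by finite gap approximation, as in \cite{BDGL}. Let $u_n$ be the finite gap solution \cite{IM} which has the first $n$ gaps of $E$, and the corresponding part of $\cD$ as its divisor at $(0,0)$. At every $(x,t)$ its Green's function is a product \eqref{eq:prod}. By \eqref{eq:gaps}, each coefficient in the expansion of $\log(-2ikg)$ in powers of $1/\lambda$ is bounded uniformly in $n,x,t$. By \eqref{eq:formal}, the coefficient of $\lambda^{-p-1}$ is a nonzero multiple of $\partial_x^{2p}u_n$ plus a polynomial in derivatives of order at most $2p-2$. These are the trace formulas. Induction, interpolation and \eqref{eq:kdv} now bound all derivatives of $u_n$ uniformly.

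A subsequence converges in $C^\infty_{\rm loc}(\R^2)$ to a solution $u$ with bounded derivatives. The Weyl functions converge as well. By \eqref{eq:kappa}, those of $u$ at $(0,0)$ are $m_\pm^\cD$.

To prove periodicity, take $x=0$ and define
\[
\mathcal M=S(0)\begin{pmatrix}e^{i\Theta}&0\\0&e^{-i\Theta}\end{pmatrix}S(0)^{-1}
=\begin{pmatrix}\cos\Theta-\beta\eta&\beta\\-\beta m_+^\cD m_-^\cD&\cos\Theta+\beta\eta\end{pmatrix},\qquad \beta=-2ig_\mu\sin\Theta .
\]
The function $\beta$ is real on $\R$. It is locally bounded, since the entire function $\sin^2\Theta$ vanishes at the edges. Hence $\beta$ is entire, and it vanishes at every $\mu_j$. The functions $\eta$ and $m_+^\cD m_-^\cD=\eta^2-(2g_\mu)^{-2}$ are meromorphic, with at most simple poles at the $\mu_j$. Thus $\mathcal M$ is a real entire matrix with determinant $1$. It has finite order by the remarks in Section \ref{sec:PL}.

Put $R=Y(t+T)\mathcal M^{-1}Y(t)^{-1}$. By \eqref{eq:YS} and \eqref{eq:norm}, $RS(t)=S(t+T)\operatorname{diag}(d_+,d_-)$ with $d_\pm=1+O(k^{-1})$. Lemma \ref{lma:unique} gives $S(t+T)=S(t)$, and so $u(\cdot,t+T)=u(\cdot,t)$. For $t=0$ it also gives $Y(T)=\mathcal M$, and hence $\Delta=\cos\Theta$. Uniqueness follows from Lemma \ref{lma:apriori} and Corollary \ref{cor:unique}.

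By \eqref{eq:g}, each $u(\cdot,t)$ is reflectionless with essential spectrum $E$. It has no eigenvalue outside $E$, by Lemma \ref{lma:weyl} and the same fact at $t=0$. It is therefore almost periodic by Theorem \ref{thm:SY}. Since $t\mapsto u(\cdot,t)$ is periodic and Lipschitz in the supremum norm, $u$ is almost periodic on $\R^2$.
\end{proof}

We next characterize these solutions. For a $T$-periodic solution we extend $g$ and $e^{i\Theta}$ to $\C\setminus E$ by reflection.

\begin{defn}
A $T$-periodic solution is \emph{regular} if, for all $(x,t)$, the function $g$ is holomorphic in $\C\setminus E$ and is $O(|\lambda-e|^{-1/2})$ near each $e\in E$.
\end{defn}

By \eqref{eq:g}, regularity says that $b$ vanishes to prescribed orders at prescribed points. The same conditions therefore hold for $g'$ and $g''$. Note also that inside the bands
\begin{equation}\label{eq:sign}
\im m_+=-\im m_-=\frac{\sin\Theta}{b}=\frac{1}{-2ig}\ge0 .
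\end{equation}

\begin{lma}\label{lma:auto}
The bound on $g$ near $e\in E$ holds for every $T$-periodic solution, except possibly when $K$ is critical, $e=\lambda_*$, and $M(\lambda_*)$ is not a multiple of the identity. A solution on the line is regular unless $K$ is barred and $\lambda_*$ is an eigenvalue of $L$.
\end{lma}

\begin{proof}
The order of $g$ at $e$ is half an odd integer if $e$ is an edge. Otherwise it is an even integer, by \eqref{eq:sign}. So it suffices to show that the order is at least $-1$. Outside the exceptional case this follows from \eqref{eq:g} and Remark \ref{rmk:zeros}. On the line it always holds, because $g$ is Herglotz. On the line, moreover, a pole of $g$ in $\C\setminus E$ is both an eigenvalue of $L$ and a real zero of $\sin\Theta$.
\end{proof}

\begin{prop}\label{prop:regular}
A regular solution on the line with comb $K$ equals $u_{K,\cD}$ for a unique $\cD$. A regular solution on a half line agrees with some $u_{K,\cD}$ for all large $x$.
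\end{prop}

\begin{proof}
We work at a point $(x_1,0)$, with $x_1=0$ on the line. By \eqref{eq:sign}, $\arg g=\pi/2$ modulo $2\pi$ on every band. Passing over a real point at which $g$ has order $p$ changes $\arg g$ by $-\pi p$. Hence the orders of $g$ in a closed gap add up to an even integer. In particular, it cannot happen that both edges have order $-\frac12$ and there is no zero between them. So $g$ has a zero $\mu_j$ in each closed gap.

The quotient $g/g_\mu$ is locally bounded and real on $\R$, and so it is entire. It has finite order, since $4(\Delta^2-1)(g/g_\mu)^2=b^2/g_\mu^2$. It tends to $1$ on good rays by Lemma \ref{lma:Y}. Therefore $g=g_\mu$.

Differentiating the first formula in \eqref{eq:g} gives
\[
m_++m_-=\frac{g'}{g},\qquad m_+m_-=\frac{g''}{2g}-u+\lambda .
\]
Both functions are meromorphic in $\C$, and by regularity they have at most simple poles at the $\mu_j$. Since $(m_++m_-)^2=4m_+m_-+g_\mu^{-2}$, the principal part of $(m_++m_-)/2$ at $\mu_j$ is $\sigma_j\kappa_j/(\mu_j-\lambda)$ for a signature $\sigma_j$. This defines a divisor $\cD$. The entire function $m_++(2g_\mu)^{-1}-\eta$ has finite order and tends to zero on good rays, so it vanishes. Thus $m_\pm=m_\pm^\cD$.

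Corollary \ref{cor:unique} now proves the claim on the line. On a half line it shows that $u$ is a translate of $u_{K,\cD}$ for $x\ge x_1$. This translate is regular by Lemma \ref{lma:auto}, so it is again of the form $u_{K,\cD'}$.
\end{proof}

\section{Solutions on the Line}\label{sec:line}

We remove the singularities of $g$ with the binary Darboux transformation, also called double commutation. The following algebraic identities are classical \cite{MS,GT}.

\begin{lma}\label{lma:darboux}
Let $\varphi=(\varphi_1,\dots,\varphi_N)^{\mathsf T}$ be complex Lax solutions with distinct parameters $\lambda_n$. Let $D(x,t)$ be an invertible symmetric matrix such that
\[
D_{nm}'=-\varphi_n\varphi_m,\qquad \partial_tD_{nm}=-J(\varphi_n,\varphi_m),\qquad(\lambda_m-\lambda_n)D_{nm}=W(\varphi_n,\varphi_m).
\]
Then $\tilde u=u-2(\log\det D)''$ solves \eqref{eq:kdv}, and $(D^{-1}\varphi)_n$ is a Lax solution for $\tilde u$ at $\lambda_n$. For every other $\lambda$, the map
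\begin{equation}\label{eq:darboux}
\psi\mapsto\tilde\psi=\psi-\sum_n(D^{-1}\varphi)_n\frac{W(\varphi_n,\psi)}{\lambda-\lambda_n}
\end{equation}
takes Lax solutions for $u$ to Lax solutions for $\tilde u$ and preserves Wronskians.
\end{lma}

In our applications $\tilde u$ is real, $\varphi_n(x,t+T)=\pm\varphi_n(x,t)$, and $D$ is $\int_x^\infty\varphi\varphi^{\mathsf T}$ plus a constant diagonal matrix. The three identities for $D$ then follow from \eqref{eq:J} and Lemma \ref{lma:weyl}. The map \eqref{eq:darboux} commutes with the time shift. Hence $\tilde u$ is $T$-periodic with the same comb as $u$, and
\begin{equation}\label{eq:gtilde}
\tilde g=\frac{\tilde\psi_+\tilde\psi_-}{W(\psi_+,\psi_-)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is Proposition \ref{prop:exist}.

In part (2), $\lambda_*$ is not in the spectrum of $u_{K,\cD}$. So $\psi$ exists, is unique up to sign, decays exponentially at $+\infty$, and is not square integrable at $-\infty$. It is a Floquet solution by Lemma \ref{lma:weyl}, with multiplier $\Delta(\lambda_*)=\pm1$. Apply Lemma \ref{lma:darboux} with $\varphi_1=\sqrt\gamma\,\psi$ and $D=1+\gamma\int_x^\infty\psi^2$. It shows that \eqref{eq:breather} is a $T$-periodic solution with comb $K$. The function $f=\sqrt\gamma\,\psi/D$ satisfies $\int_{-\infty}^xf^2=1/D$, so it is a normalized eigenfunction with eigenvalue $\lambda_*$. On $x\ge0$, the difference $u_{K,\cD,\gamma}-u_{K,\cD}$ and all its derivatives decay exponentially.

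For part (3), let $u$ be any $T$-periodic solution on $\R$, and let $K$ be its comb. If $u$ is regular, Proposition \ref{prop:regular} applies. Otherwise, by Lemma \ref{lma:auto}, $K$ is barred and there is a real Lax solution $f$ at $\lambda_*$ with $\int f^2dx=1$. The norm is independent of $t$ by Lemma \ref{lma:weyl}. Apply Lemma \ref{lma:darboux} with $\varphi_1=if$ and
\[
D=1-\int_x^\infty f^2=\int_{-\infty}^xf^2>0 .
\]
We obtain a $T$-periodic solution $v$ on $\R$ with comb $K$. Its Lax solution $f/D$ satisfies $\int_x^\infty(f/D)^2=1/D-1$. It is square integrable at $+\infty$ but not at $-\infty$, so $\lambda_*$ is not an eigenvalue for $v$. Hence $v=u_{K,\cD}$ for some $\cD$, and $f/D=\pm\sqrt\gamma\,\psi$ for some $\gamma>0$. Then $u=v-2(\log(1/D))''=u_{K,\cD,\gamma}$.

The two transformations are inverse to each other, so $u$ determines $\cD$ and $\gamma$. The symmetry $(x,t)\mapsto(-x,-t)$ gives the convergence as $x\to-\infty$ and the bounds on $x\le0$.
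\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The function $r=e^{i\Theta}$ solves Riemann--Hilbert problem \ref{rhp}, by Lemma \ref{lma:m} and \eqref{eq:Ybound}. A periodic potential has no eigenvalues, so a solution that is periodic in both variables has spectrum $E(K)$. Conversely, a periodic potential is reflectionless. If its spectrum is $E(K)$, it is the initial value of some $u_{K,\cD}$, and the two solutions coincide by Corollary \ref{cor:unique}.

In part (2) we may assume that the decay is at $+\infty$. Put $c=a/(6T)$. Then $u(x+6ct,t)+c$ is a $T$-periodic solution. Its background $u_{K,\cD}$ is almost periodic and tends to $c$ at $t=0$, so it is the constant $c$. On a constant background, \eqref{eq:breather} is the one soliton solution.
\end{proof}

\section{Solutions on a Half Line}\label{sec:half}

On a half line $g$ may have a pole at each point of
\[
\Lambda=\{\lambda\in\C\setminus E:\Delta(\lambda)^2=1\}.
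\]
This set consists of the points $\Theta^{-1}(n\pi)$ with $n\pi<-\ell$, their conjugates, and $\lambda_*$ if $K$ is barred. All of them are simple zeros of $\sin\Theta$. They correspond to evanescent waves, and we remove them all at once.

\begin{prop}\label{prop:evanescent}
Let $u$ be $T$-periodic on a half line, and suppose that $g=O(|\lambda-e|^{-1/2})$ near every $e\in E$, for all $(x,t)$. Then $\sup_t|u-u_{K,\cD}|=O(e^{-\delta x})$ for some $\cD$ and some $\delta>0$.
\end{prop}

\begin{proof}
Enumerate $\Lambda$ as $\lambda_1,\lambda_2,\dots$ in order of modulus. Near $\lambda_n$ choose $\psi_+$ holomorphic and nonzero, and a holomorphic Lax solution $\chi$ with $W(\psi_+,\chi)=1$. This is also possible at $\lambda_*$. Indeed, $m_+$ is meromorphic and real there by \eqref{eq:g}, so $\lambda_*$ is not in the essential spectrum.

The time shift takes $\chi$ to $e^{-i\Theta}\chi+\alpha\psi_+$ with $\alpha(\lambda)$ holomorphic. So we may take $\psi_-=\chi+i\alpha\psi_+/(2\sin\Theta)$, and then $g=\psi_+\psi_-$. It follows that
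\begin{equation}\label{eq:res}
\operatorname*{Res}_{\lambda=\lambda_n}g=\varphi_n^2,
\end{equation}
where $\varphi_n$ is a constant multiple of $\psi_+(\cdot,\cdot,\lambda_n)$. If $\varphi_n=0$, then $\psi_-$ is holomorphic at $\lambda_n$. Otherwise we rescale $\psi_\pm$ so that
\begin{equation}\label{eq:pole}
\psi_+|_{\lambda=\lambda_n}=\varphi_n,\qquad \psi_-=\frac{\psi_+}{\lambda-\lambda_n}+\chi_1,\qquad W(\psi_+,\chi_1)=1,
\end{equation}
with $\chi_1$ holomorphic.

We next estimate $\varphi_n$. Put $k_n=\sqrt{\lambda_n}$. By \eqref{eq:norm}, Rouch\'e's theorem and the univalence of $\Theta$,
\[
|k_n|\asymp n^{1/3},\qquad \im k_n\sim\tfrac{\sqrt3}2|k_n|,\qquad \im k_n^3=O(1),\qquad|\Theta_\lambda(\lambda_n)|\to\infty .
\]
Formulas \eqref{eq:g} and \eqref{eq:Ybound} give $|\varphi_n(0,t)|\le e^{C|k_n|}$ for large $n$. The uniform estimate in Lemma \ref{lma:m} then gives
\begin{equation}\label{eq:decay}
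|\varphi_n|+|\varphi_n'|\le e^{|k_n|(C-x/2)},\qquad x\ge0 .
\end{equation}
Each of the finitely many remaining $\varphi_n$ decays exponentially. Hence there are $x_0$ and $\delta>0$ such that $\sum_n(|\varphi_n|+|\varphi_n'|)\le Ce^{-\delta x}$ for $x\ge x_0$ and all $t$.

Let $D=1+\int_x^\infty\varphi\varphi^{\mathsf T}$, acting on $\ell^2$. After increasing $x_0$, the trace norm of $D-1$ is at most $\frac12$. Each derivative of $\varphi_n$ costs only a power of $k_n$, locally in $(x,t)$. So by \eqref{eq:decay} the finite truncations converge in $C^\infty_{\rm loc}$, and Lemma \ref{lma:darboux} holds for $D$. The determinant is unchanged by permutations and sign changes of the $\varphi_n$. Complex conjugation acts in this way, by \eqref{eq:res}, so the determinant is real. Thus $\tilde u=u-2(\log\det D)''$ is a $T$-periodic solution for $x>x_0$. Since $(\log\det D)'=-\varphi^{\mathsf T}D^{-1}\varphi$, we have $|u-\tilde u|\le Ce^{-2\delta x}$.

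By Proposition \ref{prop:regular} it remains to show that $\tilde u$ is regular. Away from those $\lambda_n$ with $\varphi_n\ne0$, formulas \eqref{eq:darboux} and \eqref{eq:gtilde} express $\tilde g$ as a linear combination of $g,g',g''$ with holomorphic coefficients. So only these $\lambda_n$ need to be examined. For $\psi=\psi_+$, the quotients in \eqref{eq:darboux} equal $\int_x^\infty\varphi_m\psi_+$. Hence $\tilde\psi_+$ is holomorphic at $\lambda_n$, with value
\[
\varphi_n-\big((D-1)D^{-1}\varphi\big)_n=(D^{-1}\varphi)_n .
\]
The function $\tilde\chi_1$ has at most a simple pole, with residue $-(D^{-1}\varphi)_n$. The two residues cancel in the transform of \eqref{eq:pole}. Thus $\tilde\psi_-$ and $\tilde g$ are holomorphic at $\lambda_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:half}]
The comb is given by Proposition \ref{prop:direct}. The divisor is unique, since an almost periodic function that tends to zero vanishes. By Lemma \ref{lma:auto} and Proposition \ref{prop:evanescent}, only one case remains: $K$ is critical and $M(\lambda_*)$ is a nontrivial Jordan block. It requires one more transformation, which removes a slowly decaying tail.

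Put $\epsilon=\lambda-\lambda_*$, so that $|\sin\Theta|\asymp|\epsilon|^\nu$ with $\nu\in\{\frac32,2\}$. Choose a point $(x_1,0)$ at which $b(\lambda_*)\ne0$, and normalize $\psi_\pm=1$ there. By \eqref{eq:g},
\begin{equation}\label{eq:jordan}
\psi_\pm=\psi_0+O(|\epsilon|^\nu),\qquad|W(\psi_+,\psi_-)|\asymp|\epsilon|^\nu ,
\end{equation}
locally in $C^1$. Here $\psi_0$ is the Lax solution with value $1$ and slope $b'/(2b)$ at $(x_1,0)$. It is holomorphic at $\lambda_*$, and its value $\varphi$ at $\lambda_*$ is real.

Along $\epsilon=iy$ with $y\downarrow0$, the integral $\int_{x_1}^\infty|\psi_+|^2=\im m_+/y$ at $t=0$ stays bounded. So $\varphi$ is square integrable at $+\infty$, and $\psi_+\to\varphi$ weakly in $L^2$. The proof of Lemma \ref{lma:weyl} gives the same at every $t$. Put $F=\int_x^\infty\varphi^2>0$. Along the same path, $W(\varphi,\psi_+)/\epsilon=\int_x^\infty\varphi\psi_+\to F$. Since $W(\varphi,\psi_0)/\epsilon$ is holomorphic, \eqref{eq:jordan} gives
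\[
W(\varphi,\psi_\pm)/\epsilon=F+O(|\epsilon|^{\nu-1}).
\]
Apply Lemma \ref{lma:darboux} with $\varphi_1=\varphi$ and $D=F$. Then $\tilde\psi_\pm=O(|\epsilon|^{\nu-1})$, and \eqref{eq:gtilde} gives $\tilde g=O(|\epsilon|^{\nu-2})=O(|\epsilon|^{-1/2})$. So Proposition \ref{prop:evanescent} applies to $\tilde u$, and $\tilde u-u_{K,\cD}\to0$ uniformly in $t$ for some $\cD$.

It remains to show that $u-\tilde u\to0$. Put $\tilde\varphi=\varphi/F$ and $\tilde F=1/F$. Then $\tilde F'=\tilde\varphi^2$ and
\begin{equation}\label{eq:tail}
u-\tilde u=-2(\log\tilde F)''=-4\frac{\tilde\varphi\tilde\varphi'}{\tilde F}+2\frac{\tilde\varphi^4}{\tilde F^2}.
\end{equation}
Take any $x_n\to\infty$ and any $t_n$, and let $f_n(y)=\tilde\varphi(x_n+y,t_n)\,\tilde F(x_n,t_n)^{-1/2}$. Then $\int_{-x_n}^0f_n^2\le1$. Along a subsequence, the translates of $u_{K,\cD}$ by $(x_n,t_n)$ converge in $C^\infty_{\rm loc}$ to a $T$-periodic solution $v$ on the line with comb $K$. Along a further subsequence, $f_n$ converges in $C^1_{\rm loc}$ to a solution $f\in L^2(-\infty,0)$ of $-f''+v(\cdot,0)f=\lambda_*f$.

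Suppose that $f(y_0)\ne0$ for some $y_0$. Let $\rho$ be the Dirichlet spectral measure of $v(\cdot,0)$ on $(-\infty,y_0)$. The spectral transform of $f$ has modulus $|f(y_0)|/|s-\lambda_*|$, so $\int(s-\lambda_*)^{-2}d\rho(s)<\infty$. On the other hand, $v$ is regular by Lemma \ref{lma:auto}. By \eqref{eq:sign}, the density of $\rho$ is then at least $c|s-\lambda_*|^{1/2}$ on $E$ near $\lambda_*$, and the integral diverges. Hence $f=0$. So $f_n(0)$ and $f_n'(0)$ tend to zero, and so does \eqref{eq:tail} at $(x_n,t_n)$.
\end{proof}

\section{Periodicity in Both Space and Time}\label{sec:double}

We use two known facts about solutions with period $1$ in $x$ and mean zero.

The first is the existence of Birkhoff coordinates \cite{KP}. Every rapidly decreasing sequence $I_n\ge0$, $n\ge1$, is the sequence of actions of a smooth potential, whose $n$th gap is open exactly when $I_n>0$. The KdV flow preserves the actions and rotates the $n$th angle with frequency $(2\pi n)^3+\omega_n(I)$. Translation rotates it with frequency $2\pi n$.

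The second is due to Kappeler, Maspero, Molnar and Topalov \cite{KMMT}. The map $\omega=(\omega_n)$ is the gradient of a function that extends real analytically to a ball $\mathcal B$ about the origin of $\ell^2$, and its differential at the origin is negative definite. We shrink $\mathcal B$ so that $d\omega$ is negative definite throughout.

\begin{proof}[Proof of Theorem \ref{thm:double}]
If $v$ is a solution with mean zero and actions $I$, then $c+v(x+6ct,t)$ is a solution with mean $c$. It has period $T$ provided that, for each $n$ with $I_n>0$, there is an integer $p_n$ with
\begin{equation}\label{eq:resonance}
(2\pi n)^3+12\pi nc+\omega_n(I)=\frac{2\pi p_n}{T}.
\end{equation}
Fix $\delta>0$ so that all sequences with $|I_n|\le\delta e^{-n}$ lie in $\mathcal B$. A \emph{branch} consists of a finite set $\mathcal S$ of indices, integers $p_n$ for $n\in\mathcal S$, an open interval $U$, and an analytic map $c\mapsto I(c)$ on $U$. We require that $I(c)$ is supported on $\mathcal S$, and that for $n\in\mathcal S$ it satisfies \eqref{eq:resonance} and $0<I_n(c)<\delta e^{-n}$. An \emph{extension} is a branch $\tilde I$ over a subinterval of $U$, with one more index and the same integers on $\mathcal S$, such that $\tilde I_n>(1-2^{-|\mathcal S|-1})I_n$ for $n\in\mathcal S$.

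We claim that every compact subinterval $U_0\subset U$ of positive length contains the interval of an extension. Let $\phi_n(c)$ be the left side of \eqref{eq:resonance} evaluated at $I(c)$. On $U_0$ we have $d\phi_n/dc=12\pi n+O(1)$, uniformly in $n$. So for a large $n\notin\mathcal S$ there is an interior point $c_0$ of $U_0$ at which $\phi_n=2\pi p_n/T$ for an integer $p_n$, and $d\phi_n/dc\ne0$.

The finite principal blocks of $d\omega$ are invertible. The implicit function theorem therefore solves \eqref{eq:resonance} on $\mathcal S\cup\{n\}$ by an analytic $\tilde I(c)$, supported on this set, with $\tilde I(c_0)=I(c_0)$. Suppose that $d\tilde I_n/dc$ vanished at $c_0$. The differentiated equations on $\mathcal S$ would give $d\tilde I/dc=dI/dc$ there, and the $n$th equation would give $d\phi_n/dc=0$. This is a contradiction. Hence $\tilde I_n$ is positive on one side of $c_0$, and a short interval on that side carries an extension. This proves the claim.

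Start from $\mathcal S=\emptyset$, $U=\R$ and $I=0$. For each branch choose a maximal family of extensions with disjoint intervals, and repeat. By the claim, the intervals of each generation have an open dense union. A point $c$ in the intersection of these unions lies in an infinite chain of extensions. Along this chain the actions at $c$ are dominated by $\delta e^{-n}$, so a subsequence converges in $\ell^2$ to a rapidly decreasing sequence $I$. Since $\prod_j(1-2^{-j-1})>0$, we have $I_n>0$ exactly for the infinitely many indices of the chain. Equation \eqref{eq:resonance} holds for each of them by continuity.
\end{proof}

\end{document}
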